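\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PR}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\en}{\mathcal{E}}
\newcommand{\cl}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dd}{\,\mathrm{d}}

\title[Random stirring on highly nonamenable graphs]{Sharp phase transition in the random stirring model on highly nonamenable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
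We prove that the random stirring model has a single critical time for infinite cycles on every unimodular transitive graph whose spectral radius is below an absolute constant. Cycles are finite up to and including this time, and infinite cycles exist at all later times. The density of infinite cycles, the mean subcritical cycle length and the critical tail of the cycle length have the mean-field exponents. In particular, every finitely generated nonamenable group has a Cayley graph on which T\'oth's conjecture of a critical point holds. The conjecture was previously known for regular trees.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be an infinite, connected, vertex-transitive simple graph of finite degree $d$, with a distinguished vertex $\phi$. Give each edge an independent Poisson clock of rate one, and exchange the particles at its two ends whenever it rings. The resulting permutations $\sigma_t$ of $V$, $t\ge0$, form the random stirring model, or interchange process. Write $\ell\in\{1,2,\dots,\infty\}$ for the length of the cycle of $\phi$.

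At small times all cycles are finite. A new transposition can split a cycle as well as merge two, so infinite cycles, once present, have no evident reason to persist. T\'oth conjectured that on a broad class of transitive graphs there is nevertheless a single critical time (see the introduction of \cite{ham15}). Hammond \cite{ham15} proved this for regular trees of high degree. To our knowledge, trees are still the only infinite graphs for which the literature contains a proof. We prove the conjecture for a class of graphs that is defined by a spectral condition, and we determine the behaviour at the critical point.

Let $J$ be the transition matrix of simple random walk on $G$. Its norm $\rho$ on $\ell^2(V)$ is the spectral radius, and $G$ is nonamenable when $\rho<1$. We assume throughout that $G$ is \emph{unimodular}, meaning that it obeys the mass transport principle: $\sum_x f(\phi,x)=\sum_x f(x,\phi)$ for every $f:V^2\to[0,\infty]$ that is invariant under the automorphisms of $G$. All Cayley graphs are unimodular.

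\begin{theorem}\label{thm}
There are absolute constants $\rho_0,c,C>0$ with the following property. If $\rho\le\rho_0$, then there exists $T_c$, with $|dT_c-1|\le C\rho$, such that almost surely $\sigma_t$ has no infinite cycle if $t\le T_c$, and almost surely $\sigma_t$ has an infinite cycle if $t>T_c$. Moreover:
\begin{enumerate}
\item if $t<T_c$, then $\displaystyle \frac{1-C\rho}{d(T_c-t)}\le \E\,\ell\le\frac{1+C\rho}{d(T_c-t)}$;
\item if $t=T_c$, then $cn^{-1/2}\le\PR(\ell\ge n)\le Cn^{-1/2}$ for all $n\ge1$;
\item if $t>T_c$, then $c\min\{d(t-T_c),1\}\le\PR(\ell=\infty)\le C\min\{d(t-T_c),1\}$.
\end{enumerate}
\end{theorem}

Here are three families to which the theorem applies.
\begin{itemize}
\item Suitable Cayley graphs of \emph{any} finitely generated nonamenable group. Indeed, Thom \cite{thom} showed that such a group has finite symmetric generating sets of arbitrarily small spectral radius.
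\item The product of any unimodular transitive graph, such as $\Z^n$, with a $k$-regular tree for large enough $k$. If the first factor has degree $d'$, then $\rho\le(d'+2\sqrt k)/(d'+k)$.
\item Regular tessellations of the hyperbolic plane with high vertex degree, including triangulations. A planar graph can be oriented with out-degrees at most three, which gives $\rho\le2\sqrt{3/d}$.
\end{itemize}

Near the transition, any fixed spectral gap is enough, provided that the degree is high. The next result covers, for example, high Cartesian powers of an arbitrary nonamenable Cayley graph.

\begin{theorem}\label{thmlocal}
Let $\rho_1<1$, $1<\tau_*<1/\rho_1$ and $\eps>0$. There exists $d_0$ such that, if $\rho\le\rho_1$ and $d\ge d_0$, then $\PR(\ell=\infty)$ is non-decreasing in $t\in[0,\tau_*/d]$. The conclusions of Theorem~\ref{thm} hold for $t$ in this interval, with $T_c<\tau_*/d$, with $\eps$ in place of $C\rho$, and with $c$ and $C$ depending on $\tau_*$.
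\end{theorem}

The value of $\rho_0$ given by our proof is extremely small, so we do not recover the explicit ranges of degree known for trees. Nonamenability is used in an essential way, and we do not settle the conjecture for $\Z^n$.

\subsection{Glossary of notation}\mbox{}

\medskip
{\small
\begin{tabular}{lll}
$A(p)$ & length of the loop of $p$ if $p$ is dark, and zero otherwise & \S\ref{s.meander}\\
$B(p)$ & indicator that $p$ is lit & \S\ref{s.meander}\\
$\chi$ & $\E A(p)=\partial_hM$ & \S\ref{s.meander}\\
dark, lit & lying on a loop without, or with, a mark & \S\ref{s.meander}\\
$\eta$ & small parameter that controls cycles in $G$ & \eqref{e.eta}\\
$h$ & intensity of marks & \S\ref{s.meander}\\
$M$ & $\E B(p)=\E(1-e^{-h\ell})$ & \S\ref{s.meander}\\
$p_\infty$ & $\PR(\ell=\infty)$ & \S\ref{s.meander}\\
$\tau$ & $td$ & \S\ref{s.meander}\\
$W(p,q)$ & pivotal weight of the pair of points $p,q$ & Definition~\ref{d.w}\\
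$W^*$ & $\sup_{p\ne q}\E W(p,q)$ & \S\ref{s.main}\\
$x\leftrightarrow y$ & $x$ and $y$ are joined by edges that support bars & \S\ref{s.tools}
\end{tabular}}

\subsection{Cyclic-time random meander and marks}\label{s.meander}

We use the terminology of \cite{ham15}. A \emph{point} is an element of $V\times[0,1)$. Its second coordinate, the height, is read modulo one, and the set $\{x\}\times[0,1)$ is the \emph{pole} at $x$. A \emph{bar} is an element $(e,s)$ of $E\times[0,1)$. It is supported on $e$, and its \emph{joints} are the points of height $s$ on the poles at the two ends of $e$.

Take a Poisson process of bars of intensity $t$. The \emph{meander} from a point $p$ climbs its pole at unit speed and jumps across each bar whose joint it reaches. We take it to be right-continuous. Almost surely this defines a flow for all positive and negative times. We call its orbits \emph{loops}, and write $\ell(p)$ for the period of $p$, which may be infinite. The time-one map on the points of height zero has the law of $\sigma_t$, so that we may take $\ell=\ell(\phi,0)$. We use $\tau=td$ as the parameter, and set $p_\infty(\tau)=\PR_\tau(\ell=\infty)$.

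For $h>0$, add an independent Poisson process of \emph{marks} on $V\times[0,1)$ of intensity $h$. A configuration $\omega$ consists of the bars and the marks. Its law is invariant under automorphisms of $G$ and under rotation of the heights. Almost surely, every infinite loop meets infinitely many marks in each direction. A point is \emph{lit} if its loop contains a mark, and is \emph{dark} otherwise; dark loops are finite. Put
\[
A(p)=\ell(p)\one\{p\text{ is dark}\},\qquad B(p)=\one\{p\text{ is lit}\},
\]
and
\[
M(\tau,h)=\E B(p)=\E\big(1-e^{-h\ell}\big),\qquad \chi(\tau,h)=\E A(p)=\partial_hM(\tau,h).
\]
Then $M(\tau,h)\downarrow p_\infty(\tau)$ as $h\downarrow0$. Since $\ell\ge1$, and $\ell=1$ when the pole at $\phi$ has no joint,
\begin{equation}\label{e.trivial}
M\ge1-e^{-h},\qquad \chi\ge e^{-\tau-h}.
\end{equation}

\subsection{Earlier work and related methods}

The model is due to Harris \cite{harris}. T\'oth \cite{toth} related a weighted version of it to the quantum Heisenberg ferromagnet. Angel \cite{angel} and Hammond \cite{ham13} proved that infinite cycles occur on regular trees. A unique critical time was obtained for offspring degree at least $764$ in \cite{ham15}, at least $56$ by Hammond and Hegde \cite{hh}, and at least $16$ by Betz, Ehlert, Lees and Roth \cite{belr}, who also proved local sharpness for offspring degree at least three. These arguments use the fact that, on a tree, an edge supporting exactly one bar separates two independent systems. That property fails when $G$ has cycles.

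Elboim and Sly \cite{es} proved that $\Z^n$, $n\ge5$, has infinite cycles at large times, and they record the existence of a critical time as an open problem. On Cayley graphs, infinite cycles are known to be indistinguishable \cite{ept}. For macroscopic cycles on finite graphs, see \cite{schramm} for the complete graph and \cite{poudevigne,klippel} for sparse random graphs.

Our plan is that of \cite{ham15}: compare the two signs of pivotality near the transition, and treat larger times separately. Several tools come from percolation theory. The marks are the ghost field of Aizenman and Barsky \cite{ab}. Small spectral radius is a familiar hypothesis there \cite{psn,schonmann}, as is the derivation of exponents from differential inequalities \cite{an,ba}. In Section~\ref{s.critical} we adapt a relative entropy argument from \cite{dm,hut22}, and Hutchcroft's use \cite{hut20} of the inequality of O'Donnell, Saks, Schramm and Servedio \cite{osss} with a ghost field. The percolation proofs also rely on monotonicity and on the BK inequality, which are not available for loops. Sections~\ref{s.tools}--\ref{s.estimates} supply a substitute.

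Section~\ref{s.large} uses the fact that stirring acts on exterior powers as free fermions, which goes back to Bacher \cite{bacher} and was applied to cycles by Alon and Kozma \cite{ak}. To our understanding, the device of exposing the loops that avoid a pinned set, and comparing what remains with a random walk, also appears in the recent work \cite{openai} on the Heisenberg ferromagnet. We use no result from that work.

\subsection{Monotonicity near the transition, and large times}

Given $\tau_*>1$, define
\begin{equation}\label{e.eta}
\eta=\sum_{L\ge1}(L+1)^4\,\tau_*^L\,\max_{x,y}J^L(x,y).
\end{equation}
Note that $\eta\ge1/d$, and that $J^L(x,y)\le\min\{\rho^L,1/d\}$ for $L\ge1$. Our central estimate says that $M$ solves the mean-field equation $\partial_\tau M=M\partial_hM$ up to a small \emph{relative} error, uniformly as $h\downarrow0$.

\begin{proposition}\label{p.burgers}
For each $\tau_*>1$ there exists $C$ such that, if $\eta\le1/C$, then
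\[
|\partial_\tau M-M\chi|\le C\eta\,M\chi\qquad\text{for }0\le\tau\le\tau_*,\ 0<h\le1.
\]
\end{proposition}

From it we will deduce a description of the transition.

\begin{proposition}\label{p.window}
For each $\tau_*>1$ there exist $\eta_0,c,C>0$ such that the following holds if $\eta\le\eta_0$. The function $p_\infty$ is non-decreasing on $[0,\tau_*]$, and there is $\tau_c\in(0,\tau_*)$, with $|\tau_c-1|\le C\eta$, such that
\begin{enumerate}
\item $|(\tau_c-\tau)\,\E_\tau\ell-1|\le C\eta$ for $0\le\tau<\tau_c$;
\item $cn^{-1/2}\le\PR_{\tau_c}(\ell\ge n)\le Cn^{-1/2}$ for $n\ge1$;
\item $c(\tau-\tau_c)\le p_\infty(\tau)\le C(\tau-\tau_c)$ for $\tau_c\le\tau\le\tau_*$.
\end{enumerate}
\end{proposition}

A different argument handles all larger times.

\begin{proposition}\label{p.large}
There are absolute constants $\tau_0>2$ and $\rho_2>0$ such that $p_\infty(\tau)\ge1/8$ whenever $\rho\le\rho_2$ and $\tau\ge\tau_0$.
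\end{proposition}

\noindent{\bf Proof of Theorems~\ref{thm} and~\ref{thmlocal}.}
The existence of an infinite cycle is an invariant event for independent clocks on an infinite transitive graph. It therefore has probability zero or one, and it has probability one exactly when $p_\infty>0$.

For Theorem~\ref{thm}, take $\tau_*=\tau_0$. If $\rho\le1/(2\tau_0)$, then $\eta$ is at most a constant multiple of $\rho$. For small $\rho$, Proposition~\ref{p.window} therefore covers $\tau\le\tau_0$, with $T_c=\tau_c/d$, and Proposition~\ref{p.large} covers $\tau\ge\tau_0$. In the setting of Theorem~\ref{thmlocal},
\[
\eta\le\sum_{L\ge1}(L+1)^4\tau_*^L\min\{\rho_1^L,1/d\},
\]
which tends to zero as $d\to\infty$. So Proposition~\ref{p.window} applies. \qed

\subsection{The effect of an added bar}

\begin{definition}\label{d.w}
Let $D$ be a finite set of points, none of them a joint in $\omega$. The \emph{$D$-excursion} from $u\in D$ is the meander from $u$, run until the first positive time at which it is in $D$, or for ever if there is no such time. For distinct points $p$ and $q$, consider the two $\{p,q\}$-excursions. If the one from $p$ is unmarked and the one from $q$ is marked, let $W(p,q)$ be the duration of the one from $p$. Otherwise let $W(p,q)=0$.
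\end{definition}

An excursion of duration $T$ is unmarked with conditional probability $e^{-hT}$, so $\E W(p,q)\le1/h$. If $p$ and $q$ lie on different loops, then $W(p,q)=A(p)B(q)$. We write $\nabla_bF=F(\omega\cup\{b\})-F(\omega)$ for the effect of adding a bar $b$.

\begin{lemma}\label{l.russo}
The function $M$ is continuously differentiable on $[0,\infty)\times(0,\infty)$. With $p=(\phi,0)$ and $q_y=(y,0)$,
\begin{equation}\label{e.russo}
\partial_\tau M=\frac1d\sum_{y\sim\phi}\Big(\E\big[W(p,q_y);\text{different loops}\big]-\E\big[W(p,q_y);\text{same loop}\big]\Big),
\end{equation}
where the events refer to the loops of $p$ and $q_y$. Moreover,
\begin{equation}\label{e.influence}
\int\E|\nabla_bB(p)|\dd b=\sum_{y\sim\phi}\E W(p,q_y).
\end{equation}
\end{lemma}

\noindent{\bf Proof.}
Suppose first that bars are allowed only on a finite set of edges. Russo's formula for Poisson processes (see \cite{ham15} or \cite{lp}) gives $\partial_tM=\int\E\nabla_bB(p)\dd b$. Stop the meander from $p$ when it meets a mark or closes. Its duration $\zeta$ is stochastically dominated by an exponential variable of rate $h$. The integrand $\nabla_bB(p)$ vanishes unless $b$ has a joint on this trajectory, and such bars have measure at most $d\zeta$. Both $B(p)$ and $\nabla_bB(p)$ are almost surely determined by finitely many edges and poles. By uniform integrability, the integrated form of the formula passes to the whole of $G$. Under the monotone coupling of the Poisson processes, the same domination shows that the right side is continuous in $(t,h)$. The derivative $\partial_hM=\E[\ell e^{-h\ell}]$ is jointly continuous too, since $M$ is jointly continuous and is concave and differentiable in $h$.

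Now let $b$ have joints $p',q'$. Adding $b$ leaves the two $\{p',q'\}$-excursions unchanged and exchanges their continuations. If both are marked, or neither is, no point changes between lit and dark. Suppose that only the one from $q'$ is marked. If the excursion from $p'$ ends at $p'$, it is a dark loop, and it becomes lit. If it ends at $q'$, it is part of a lit loop, and it closes into a dark one. No other point changes status. Thus the points that change have total length $W(p',q')$, with the signs shown in \eqref{e.russo}. The case where only the excursion from $p'$ is marked is symmetric.

Finally, average over the height of $p$ and apply mass transport. This turns the integral over bars that affect a given point into an integral over points affected by the bars at a given pole. Since $\partial_\tau=d^{-1}\partial_t$, we obtain \eqref{e.russo} and \eqref{e.influence}. \qed

\subsubsection{The structure of the rest of the paper}
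Section~\ref{s.tools} gives a deterministic lemma about adding bars. Section~\ref{s.main} reduces Proposition~\ref{p.burgers} to three estimates, which are proved in Section~\ref{s.estimates}. Sections~\ref{s.critical} and~\ref{s.large} prove Propositions~\ref{p.window} and~\ref{p.large}.

The main difficulty is that, near the transition, both terms in \eqref{e.russo} come from long loops, so additive error bounds are useless. We show that any interaction between two loops is witnessed by a path of bars. Removing a path of $L$ bars costs only a power of $L$, and leaves behind a pair of excursions of the same kind as before. Each error is thus a small multiple of the quantity being estimated, and it can be absorbed.

\section{Adding finitely many bars, and basic tools}\label{s.tools}

\begin{lemma}\label{l.surgery}
Let $\widetilde\omega$ be obtained from $\omega$ by adding finitely many bars. Let $D$ be a finite set of points that contains their joints and contains no joint of $\omega$. Write $\widetilde A,\widetilde B,\widetilde W$ for quantities evaluated in $\widetilde\omega$. For distinct $p,q\in D$ that are not joints of the added bars,
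\begin{align}
\widetilde B(q)&\le\sum_{v\in D}B(v),\label{e.sb}\\
\widetilde A(p)&\le\sum_{u\in D}A(u)+\sum_{u\ne v\in D}W(u,v),\label{e.sa}\\
\widetilde W(p,q)&\le\sum_{u\ne v\in D}W(u,v).\label{e.sw}
\end{align}
The bound \eqref{e.sb} holds for every $q\in D$, and \eqref{e.sa} does not require a second point $q$.
\end{lemma}

\noindent{\bf Proof.}
In $\widetilde\omega$, the meander from a point of $D$ is a concatenation of $D$-excursions of $\omega$, with none repeated before the meander closes. If it meets a mark, then some $D$-excursion is marked, and its starting point is lit in $\omega$. This proves \eqref{e.sb}.

When $\widetilde A(p)$ or $\widetilde W(p,q)$ is positive, it is a sum of durations of distinct unmarked $D$-excursions. Consider one of these, which runs from $u$ to $u'\in D$ and has duration $T_u$.

Suppose that $u$ is lit in $\omega$. Then $u'\ne u$, and our excursion is also the $\{u,u'\}$-excursion from $u$. The $\{u,u'\}$-excursion from $u'$ is either the rest of a finite lit loop or an infinite ray, so it is marked. Hence $T_u=W(u,u')$. If instead $u$ is dark in $\omega$, then $T_u\le A(u)$. Summing over $u$ gives \eqref{e.sa}.

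If $\widetilde W(p,q)>0$, then $q$ is lit in $\widetilde\omega$, so some $v\in D$ is lit in $\omega$. Any dark $u$ lies on a different loop from $v$, whence $A(u)=W(u,v)$. This gives \eqref{e.sw}. \qed

\medskip

We use two standard facts about the Poisson process. The first is Mecke's formula \cite{lp}: for $F\ge0$,
\[
\E\sum_{b_1,\dots,b_L}F(\omega;b_1,\dots,b_L)=t^L\int\E F(\omega\cup\{b_1,\dots,b_L\};b_1,\dots,b_L)\dd b_1\cdots\mathrm{d}b_L,
\]
where the sum is over distinct bars of $\omega$. The second is the exploration property \cite[Section 2]{ham15}. If finitely many meanders are run up to stopping times, then the bars with no joint on their trajectories, and the marks off them, remain Poisson.

Write $x\leftrightarrow y$ if $x$ and $y$ are joined by a path of edges each of which supports a bar. The equivalence classes are \emph{clusters}. A \emph{bar path} of length $L$ is a self-avoiding path of $L$ edges together with a bar on each edge. In Mecke's formula, the bar paths of length $L$ from $x$ to $y$ have total mass at most
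\begin{equation}\label{e.mass}
t^Ld^LJ^L(x,y)=\tau^LJ^L(x,y).
\end{equation}

\section{Deriving monotonicity: the proof of Proposition~\ref{p.burgers}}\label{s.main}

In Sections~\ref{s.main}--\ref{s.critical} we fix $\tau_*>1$ and suppose that $0\le\tau\le\tau_*$ and $0<h\le1$. Constants $c$ and $C$ depend only on $\tau_*$ and may change from line to line. Let $W^*$ be the supremum of $\E W(p,q)$ over all pairs of distinct points, and let $W^\circ$ be the supremum over pairs on distinct poles. Both are at most $1/h$.

\subsection{The main estimates}

In the first two statements, $p$ and $q$ lie on the poles at distinct vertices $x$ and $y$.

\begin{proposition}\label{p.conn}
We have $\E[W(p,q);x\leftrightarrow y]\le4\eta W^*$.
\end{proposition}

\begin{proposition}\label{p.disc}
We have
\[
-8\eta(M\chi+W^*)\le\E[W(p,q);x\not\leftrightarrow y]-M\chi\le4\eta W^*.
\]
\end{proposition}

\begin{proposition}\label{p.pole}
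If $p\ne q$ lie on one pole, then $\E W(p,q)\le C(W^\circ+M\chi+W^*/d)$.
\end{proposition}

\subsection{Combining the estimates}\mbox{}

\medskip
\noindent{\bf Proof of Proposition~\ref{p.burgers}.}
The first two estimates give $W^\circ\le M\chi+8\eta W^*$. With the third and $1/d\le\eta$, this yields $W^*\le CM\chi+C\eta W^*$. Since $W^*$ is finite, we conclude that
\begin{equation}\label{e.wstar}
W^*\le CM\chi
\end{equation}
when $\eta$ is small enough. Points in different clusters lie on different loops. Hence each summand in \eqref{e.russo} differs from $\E[W(p,q_y);\phi\not\leftrightarrow y]$ by at most $\E[W(p,q_y);\phi\leftrightarrow y]$. By Propositions~\ref{p.conn} and~\ref{p.disc} and \eqref{e.wstar}, each summand is within $C\eta M\chi$ of $M\chi$. \qed

\section{Two excursions: the proofs of Propositions~\ref{p.conn}--\ref{p.pole}}\label{s.estimates}

\noindent{\bf Proof of Proposition~\ref{p.conn}.}
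Bound the indicator of $x\leftrightarrow y$ by the number of bar paths from $x$ to $y$ in $\omega$, and apply Mecke's formula. For a given path of length $L$, let $D$ consist of its $2L$ joints together with $p$ and $q$. By \eqref{e.sw}, the mean of $W(p,q)$ after the path is added is at most $4(L+1)^2W^*$. By \eqref{e.mass},
\[
\E[W(p,q);x\leftrightarrow y]\le\sum_{L\ge1}\tau^LJ^L(x,y)\,4(L+1)^2W^*\le4\eta W^*.\qquad\qed
\]

\medskip
\noindent{\bf Proof of Proposition~\ref{p.disc}.}
Let $\omega$ and $\omega'$ be independent configurations, and let $\cl$ be the cluster of $x$ in $\omega$. Call an edge or a pole \emph{inner} if it has a vertex in $\cl$. Define two new configurations:
\begin{itemize}
\item $\omega^1$ equals $\omega$ on inner edges and poles, and equals $\omega'$ elsewhere;
\item $\omega^2$ equals $\omega'$ on inner edges and poles, and equals $\omega$ elsewhere.
\end{itemize}
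The pair $(\omega^1,\omega^2)$ has the law of $(\omega,\omega')$. To see this, explore $\cl$ in breadth-first order, examining $\omega$ on one edge or pole at a time. Exchanging $\omega$ and $\omega'$ on everything not examined in the first $n$ steps preserves the joint law, and each coordinate of the exchanged pair is eventually constant as $n\to\infty$.

The cluster of $x$ in $\omega^1$ is $\cl$, and $A(p;\omega^1)=A(p;\omega)$. Let $\mathsf I$ be the event that the cluster of $y$ in $\omega'$ meets $\cl$. Off $\mathsf I$ we have $y\notin\cl$, and $\omega^1$ agrees with $\omega'$ on all edges and poles that meet that cluster. Thus, off $\mathsf I$,
\[
W(p,q;\omega^1)=A(p;\omega)B(q;\omega').
\]
The product on the right has unconditional mean $M\chi$. Therefore
\[
\E[W(p,q);x\not\leftrightarrow y]-M\chi=e_2-e_1,
\]
where
\[
e_1=\E\big[A(p;\omega)B(q;\omega');\mathsf I\big],\qquad e_2=\E\big[W(p,q;\omega^1);\mathsf I,\ y\notin\cl\big].
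\]

On $\mathsf I$, follow a bar path of $\omega'$ from $y$ until it first reaches $\cl$, and continue to $x$ by a bar path of $\omega$. The result is a bar path of some length $L\ge1$.

To bound $e_1$, there are $L+1$ choices for the vertex at which the path passes from $\omega'$ to $\omega$. Apply Mecke's formula in each of these independent configurations, and then use \eqref{e.sa} in $\omega$ and \eqref{e.sb} in $\omega'$. Each set $D$ has at most $2(L+1)$ points, so
\begin{align*}
e_1&\le\sum_{L\ge1}(L+1)\,\tau^LJ^L(x,y)\,\big(2(L+1)\chi+4(L+1)^2W^*\big)\,2(L+1)M\\
&\le8\eta(M\chi+W^*).
\end{align*}

To bound $e_2$, suppose also that $y\notin\cl$. The bar by which the path enters $\cl$ belongs to $\omega'$ and lies on an inner edge, so it belongs to $\omega^2$. The earlier bars belong to $\omega'$ and lie on edges that are not inner, and the later ones belong to $\omega$ and lie on inner edges. All of these belong to $\omega^1$. There are at most $L$ choices for the position of the exceptional bar. Apply Mecke's formula to the independent pair $(\omega^1,\omega^2)$, and use \eqref{e.sw} for the $L-1$ bars added to $\omega^1$. This gives
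\[
e_2\le\sum_{L\ge1}L\,\tau^LJ^L(x,y)\,4(L+1)^2W^*\le4\eta W^*.\qquad\qed
\]

\medskip
\noindent{\bf Proof of Proposition~\ref{p.pole}.}
Let $p$ and $q$ lie on the pole at $x$. Obtain $\omega^-$ from $\omega$ by deleting the bars on edges at $x$, and let $D$ consist of $p$, $q$ and the joints of the deleted bars. The number of these bars is Poisson with mean $\tau$, so $\E|D|^2\le C$. By \eqref{e.sw},
\[
W(p,q;\omega)\le\sum_{u\ne v\in D}W(u,v;\omega^-).
\]
The configuration $\omega^-$ is independent of $D$. Its law is that of $\omega$ conditioned on an event of probability $e^{-\tau}$. Given $D$, there are three kinds of term.

If $u$ and $v$ lie on distinct poles, the term has mean at most $e^\tau W^\circ$.

If both lie on the pole at $x$, which is a loop of length one in $\omega^-$, the term is at most the indicator that this pole is marked. Its mean is at most $1-e^{-h}\le CM\chi$, by \eqref{e.trivial}.

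If both lie on one other pole, the term has mean at most $e^\tau W^*$. Such a pair comes from two bars on a single edge at $x$, and the expected number of ordered pairs of this kind is $dt^2=\tau^2/d$.

Adding the three contributions proves the claim. \qed

\section{The critical point: the proof of Proposition~\ref{p.window}}\label{s.critical}

Let $\eps=C\eta$ be the relative error in Proposition~\ref{p.burgers}. Choose $\eta_0$ so that this proposition and \eqref{e.wstar} hold, and so that $\eps\le(1-1/\tau_*)/2$. In particular $\eps\le1/2$.

\subsection{Level curves}

Since $\partial_\tau M\ge0$, the limit $p_\infty$ is non-decreasing on $[0,\tau_*]$. For $0<m\le1/2$, put
\[
H(\tau,m)=\inf\{h>0:M(\tau,h)\ge m\},\qquad\tau(m)=\sup\{\tau\le\tau_*:p_\infty(\tau)<m\}.
\]
By \eqref{e.trivial}, $H<1$. For $\tau<\tau(m)$ we have $H>0$, and the implicit function theorem gives
\[
-\partial_\tau H=\partial_\tau M/\chi\in[(1-\eps)m,(1+\eps)m].
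\]
As $H(0,m)=-\log(1-m)$, it follows that $\tau(m)\le-\log(1-m)/((1-\eps)m)$. There is thus $m_0\in(0,1/2]$, depending only on $\tau_*$, such that $\tau(m)<\tau_*$ for $m\le m_0$.

For such $m$, we claim that $H(\tau,m)\to0$ as $\tau\uparrow\tau(m)$. If the limit were $h_0>0$, then $M(\tau(m),h_0/2)<m$. By continuity, $p_\infty<m$ would then hold slightly beyond $\tau(m)$, a contradiction. Integrating $\partial_\tau H$, we obtain
\begin{equation}\label{e.level}
(1-\eps)(\tau(m)-\tau)\le\frac{H(\tau,m)}m\le(1+\eps)(\tau(m)-\tau)\qquad(\tau\le\tau(m),\ m\le m_0).
\end{equation}

Define $\tau_c=\lim_{m\downarrow0}\tau(m)$. Then $p_\infty$ is zero on $[0,\tau_c)$ and positive on $(\tau_c,\tau_*]$. For $\tau<\tau_c$, monotone convergence gives $\lim_{m\downarrow0}m/H(\tau,m)=\lim_{h\downarrow0}M/h=\E_\tau\ell$. Hence
\begin{equation}\label{e.gamma}
\frac1{1+\eps}\le(\tau_c-\tau)\,\E_\tau\ell\le\frac1{1-\eps}.
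\end{equation}
Letting $m\downarrow0$ in \eqref{e.level} at $\tau=0$ shows that $(1+\eps)^{-1}\le\tau_c\le(1-\eps)^{-1}$. This proves the bound on $\tau_c$ and assertion (1).

\subsection{Upper bounds}

\begin{lemma}\label{l.entropy}
If $0<\tau<\tau_c$ and $\tau'\ge\tau$, then
\[
M(\tau',h)\le\Big(h+\frac{(\tau'-\tau)^2}{2\tau}\Big)\E_\tau\ell.
\]
\end{lemma}

\noindent{\bf Proof.}
Let $N$ be the number of distinct bars crossed by the loop of $(\phi,0)$. Let $a\le d\ell$ be the measure of the set of bar locations with a joint on this loop. A bar $b$ is crossed by the loop in $\omega\cup\{b\}$ exactly when it has a joint on the loop in $\omega$. So Mecke's formula gives $\E_\tau N=t\,\E_\tau a$.

Put $t'=\tau'/d$. By the exploration property, on finite loops the law at $\tau'$ has density $(t'/t)^Ne^{-(t'-t)a}$ with respect to the law at $\tau$. Since $\ell<\infty$ almost surely at $\tau$, Jensen's inequality gives
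\begin{align*}
1-M(\tau',h)&=\E_\tau\big[e^{-h\ell}(t'/t)^Ne^{-(t'-t)a}\big]\\
&\ge\exp\Big\{-h\,\E_\tau\ell-\big(t'-t-t\log(t'/t)\big)\E_\tau a\Big\}.
\end{align*}
Now use $t'-t-t\log(t'/t)\le(t'-t)^2/(2t)$, together with $a\le d\ell$ and $1-e^{-x}\le x$. \qed

\medskip

Take $\tau=\tau_c-\delta$ and $\tau'=\tau_c+s$, with $0<\delta\le1/4$ and $s\ge0$. By \eqref{e.gamma},
\[
M(\tau_c+s,h)\le C\delta^{-1}\big(h+(\delta+s)^2\big).
\]
The choice $s=0$, $\delta=\sqrt h/4$ gives $M(\tau_c,h)\le C\sqrt h$, so that $p_\infty(\tau_c)=0$. The choice $\delta=s$ and $h\downarrow0$ gives $p_\infty(\tau_c+s)\le Cs$ for $s\le1/4$. For larger $s$ this bound is trivial.

\subsection{Lower bounds}

We need the two-function inequality of \cite{osss}. Let $\xi=(\xi_i)$ be finitely many independent variables. Let $g$ be a $\{0,1\}$-valued function of $\xi$, computed by an algorithm that queries coordinates one at a time and queries $\xi_i$ with probability $\delta_i$. Then, for any bounded function $F$,
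\begin{equation}\label{e.osss}
\Cov(F,g)\le\sum_i\delta_i\,\E|F(\xi)-F(\xi^{(i)})|,
\end{equation}
where $\xi^{(i)}$ is $\xi$ with its $i$th coordinate resampled.

We recall the proof, to make clear that the coordinates may have any law. Let $i_1,\dots,i_n$ be the queries and let $\xi'$ be an independent copy of $\xi$. Let $\zeta^k$ equal $\xi$ at $i_{k+1},\dots,i_n$ and equal $\xi'$ elsewhere. Then $\Cov(F,g)=\E[g(\xi)(F(\zeta^0)-F(\zeta^n))]$. Given the first $k-1$ answers, and on the event $n\ge k$, the pair $(\zeta^{k-1},\zeta^k)$ has the law of $(\xi,\xi^{(i_k)})$. Summing over $k$ gives \eqref{e.osss}.

\begin{lemma}\label{l.ab}
We have $M-h\chi\le CM^2\chi$.
\end{lemma}

\noindent{\bf Proof.}
Let $F=1-e^{-h\ell}$, which is the conditional mean of $B(\phi,0)$ given the bars. Fix a finite set $\Lambda\subset V$ that contains $\phi$, and condition on the marks. As coordinates, take the bar sets of the edges meeting $\Lambda$, and one further coordinate for all other edges.

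From each mark on a pole of $\Lambda$, run the meander until it leaves $\Lambda$ or closes, querying all edges at each vertex of $\Lambda$ that it visits. Let $g_\Lambda$ indicate that one of these meanders visits $(\phi,0)$. Then $g_\Lambda\uparrow B(\phi,0)$ almost surely as $\Lambda\uparrow V$.

An edge is queried only if one of its two poles contains a lit point. If a pole contains a lit point, then its point of height zero or one of its joints is lit. By Mecke's formula and \eqref{e.sb}, this has probability at most $(1+2\tau)M$. So the query probability of each edge, averaged over the marks, is at most $CM$. The last coordinate is never queried.

The effect on $F$ of resampling an edge $e$ has mean absolute value at most twice that of deleting its bars. Restore these bars one at a time, in order of height, and use Mecke's formula. The configuration with the bars on $e$ above a given height removed has density at most $e^t$ with respect to the law of $\omega$. Hence
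\[
\sum_e\E|F(\xi)-F(\xi^{(e)})|\le2te^t\int\E|\nabla_bF|\dd b\le2\tau e^tW^*\le CM\chi,
\]
by \eqref{e.influence} and \eqref{e.wstar}. These influences do not depend on the marks.

Average \eqref{e.osss} over the marks and let $\Lambda\uparrow V$. We find that $\E F^2-M^2\le CM^2\chi$. Since $(1-e^{-x})^2\ge1-e^{-x}-xe^{-x}$ for $x\ge0$, we have $\E F^2\ge M-h\chi$. Finally, $M^2\le CM^2\chi$ by \eqref{e.trivial}. \qed

\medskip

Because $p_\infty(\tau_c)=0$, the function $H(\tau_c,\cdot)$ is the inverse of $M(\tau_c,\cdot)$. By Lemma~\ref{l.ab},
\[
\partial_m\Big(\frac{H(\tau_c,m)}m\Big)=\frac{M-h\chi}{M^2\chi}\le C,
\]
where the middle expression is evaluated at $h=H(\tau_c,m)$. By \eqref{e.level}, $H(\tau_c,m)/m\to0$ as $m\downarrow0$. So $H(\tau_c,m)\le Cm^2$, which implies that $M(\tau_c,h)\ge c\sqrt h$. Using \eqref{e.level} again gives $\tau(m)-\tau_c\le Cm$ for $m\le m_0$. Therefore $p_\infty(\tau_c+s)\ge cs$ whenever $\tau_c+s\le\tau_*$. This completes the proof of assertion (3).

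It remains to deduce (2) from $c\sqrt h\le M(\tau_c,h)\le C\sqrt h$. The upper bound follows from $(1-e^{-1})\PR_{\tau_c}(\ell\ge n)\le M(\tau_c,1/n)$. It gives in turn
\[
c\sqrt h\le M(\tau_c,h)\le\PR_{\tau_c}(\ell\ge n)+h\,\E_{\tau_c}[\ell;\ell<n]\le\PR_{\tau_c}(\ell\ge n)+Ch\sqrt n.
\]
Taking $h$ to be a small constant multiple of $1/n$ yields the lower bound. \qed

\section{Large times: the proof of Proposition~\ref{p.large}}\label{s.large}

We first express the probability of being lit as the mean escape probability of a random walk that avoids the dark loops. We then show that this walk escapes easily once the lit points have a certain density. In this section $h>0$ is arbitrary.

\subsection{An exact formula}

Fix a finite set $\Lambda\subset V$ that contains $\phi$. Call a loop \emph{confined} if it is dark and stays on the poles of $\Lambda$. Let $\Gamma$ be the union of the confined loops that do not contain $(\phi,0)$, and put
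\[
R_s=\{x\in\Lambda:(x,s)\notin\Gamma\}.
\]
This set changes at finitely many heights. When $\Gamma$ crosses a bar from $y$ to a vertex $x\in R_{s-}$, the vertex $x$ is replaced by $y$. We call this a \emph{relabelling}.

Extend functions on $R_s$ by zero, and define a symmetric operator on them by
\[
Q_sv(x)=t\sum_{y\sim x,\ y\in R_s\cup\Lambda^c}\big(v(y)-v(x)\big)-hv(x),\qquad x\in R_s.
\]
Given $\Gamma$, let $Y$ be the killed Markov process whose generator at time $s$ is $Q_{s\bmod1}$, and which moves from $x$ to $y$ when a relabelling replaces $x$ by $y$. Start it from $\phi$ at time zero. Let $r=r(\Gamma)$ be the probability that it is alive and at $\phi$ at some positive integer time.

\begin{lemma}\label{l.escape}
The loop of $(\phi,0)$ is confined with probability $\E\,r(\Gamma)$.
\end{lemma}

\noindent{\bf Proof.}
For $x,y\in\Lambda$, let $U(x,y)=1$ if the meander from $(x,0)$ is at $(y,0)$ at time one without having met a mark or left $\Lambda$. Let $U(x,y)=0$ otherwise. This is the matrix of a partial permutation, and its cycles correspond to the confined loops. For $S'\subset\Lambda$, the principal submatrix $U_{S'}$ decomposes into cycles and paths. Hence
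\begin{equation}\label{e.det}
\det(\Id-U_{S'})=\one\{U\text{ has no cycle contained in }S'\}.
\end{equation}

Fix $S\subset\Lambda\setminus\{\phi\}$. Let $\mathcal F_S$ be generated by the meanders from $S\times\{0\}$ up to time one and by the marks on them. Let $\mathsf A_S\in\mathcal F_S$ be the event that $U$ permutes $S$. On $\mathsf A_S$, these trajectories form a union $\Gamma_S$ of confined loops. Define $R_s$, $Q_s$, $Y$ and $r$ using $\Gamma_S$ in place of $\Gamma$, and let $\Pi$ be the transition matrix of $Y$ over the time interval $[0,1]$. We claim that, on $\mathsf A_S$,
\begin{equation}\label{e.wedge}
\E\big[{\textstyle\bigwedge^k}U_{\Lambda\setminus S}\,\big|\,\mathcal F_S\big]={\textstyle\bigwedge^k}\Pi\qquad\text{for every }k.
\end{equation}

Indeed, by the exploration property, $U_{\Lambda\setminus S}$ is conditionally a product, ordered by height, of the relabellings and of matrices $\Id+\Theta$ that arrive at Poisson times. A bar between $x,y\in R_s$ contributes $\Theta=-(\delta_x-\delta_y)(\delta_x-\delta_y)^{\mathsf T}$. A mark at $x\in R_s$, or a bar from $x$ to $\Lambda^c$, contributes $\Theta=-\delta_x\delta_x^{\mathsf T}$. The sum of these matrices $\Theta$, weighted by their rates, is $Q_s$.

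Let $\mathsf D_k$ denote the derivative of $\bigwedge^k$ at the identity, which is a linear map. Each $\Theta$ has rank one, so $\bigwedge^k(\Id+\Theta)=\Id+\mathsf D_k(\Theta)$ exactly. Between relabellings, the mean of the $k$th exterior power of the product therefore evolves with generator $\mathsf D_k(Q_s)$. So does the $k$th exterior power of the transition matrix of $Y$. The relabellings act on both in the same way, and \eqref{e.wedge} follows.

Expanding in principal minors, we obtain $\E[\det(\Id-U_{S'})\mid\mathcal F_S]=\det(\Id-\Pi_{S'})$ on $\mathsf A_S$ for all $S'\subset\Lambda\setminus S$. Put $S_1=\Lambda\setminus S$ and $S_2=S_1\setminus\{\phi\}$. Let $\mathsf G_S$ be the event that the points of $\Gamma$ at height zero are exactly those of $S\times\{0\}$. It occurs precisely when $\mathsf A_S$ occurs and $U$ has no cycle in $S_2$. By \eqref{e.det}, on $\mathsf A_S$,
\begin{align*}
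\PR(\mathsf G_S\mid\mathcal F_S)&=\det(\Id-\Pi_{S_2}),\\
\PR(\mathsf G_S,\ \text{the loop of $(\phi,0)$ is not confined}\mid\mathcal F_S)&=\det(\Id-\Pi_{S_1}).
\end{align*}
The row sums of $\Pi$ are at most $e^{-h}<1$. The Schur complement formula thus gives $\det(\Id-\Pi_{S_1})=(1-r(\Gamma_S))\det(\Id-\Pi_{S_2})$. Since $\Gamma=\Gamma_S$ on $\mathsf G_S$, taking expectations and summing over $S$ proves the lemma. \qed

\subsection{A well-connected set of lit points}

The next lemma is a known property of factors of independent variables; see for example \cite{ln}. We include a proof for our setting.

\begin{lemma}\label{l.var}
Let $f:V\to\{0,1\}$ be a function of $\omega$ that is equivariant under automorphisms of $G$. Then $\Var(Jf(\phi))\le\rho^2/4$.
\end{lemma}

\noindent{\bf Proof.}
The configuration is a family of independent variables indexed by edges and vertices. Write $f(x)=\E f(x)+\sum_If_I(x)$ for the orthogonal Hoeffding decomposition, where $I$ ranges over nonempty finite sets of indices. Let $V_I$ be the set of vertices that belong to $I$ or to an edge of $I$. For each $I$ and $x$, send mass $\E(Jf_I(x))^2$ from $x$, divided equally among the vertices of $V_I$. Mass transport gives
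\begin{align*}
\Var(Jf(\phi))&=\sum_{I:\,\phi\in V_I}\frac1{|V_I|}\sum_x\E(Jf_I(x))^2\\
&\le\rho^2\sum_{I:\,\phi\in V_I}\frac1{|V_I|}\sum_x\E f_I(x)^2=\rho^2\Var f(\phi).
\end{align*}
The last equality is the same transport applied to $f$, and $\Var f(\phi)\le1/4$. \qed

\medskip

We now fix the constants. Put $\kappa=1/30$, $\tau_0=64/\kappa^2$ and $\beta=\rho^2/(4\kappa^2)$. Choose $\rho_2$ so small that $\rho\le\rho_2$ implies
\begin{equation}\label{e.rho}
\rho\le\kappa/2,\qquad\beta\le\kappa,\qquad\beta^{1/2}e^{5\tau_0/2}\le1/4.
\end{equation}
We assume $\rho\le\rho_2$ from now on.

For each height $s$, let $K^0_s=\{x:(x,s)\text{ is lit}\}$, and define
\[
K^{n+1}_s=\{x\in K^0_s:J\one_{K^n_s}(x)\ge\kappa\}.
\]
These sets decrease to a set $K_s$. Call a vertex $x$ \emph{good} at height $s$ if $J\one_{K_s}(x)\ge\kappa$, and \emph{bad} otherwise. Every vertex of $K_s$ is good.

\begin{lemma}\label{l.core}
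If $M\ge3\kappa$, then $\phi$ is bad at any given height with probability at most $\beta$.
\end{lemma}

\noindent{\bf Proof.}
Suppose that $\PR(\phi\in K_s^n)\ge2\kappa$, as is true for $n=0$. By Lemma~\ref{l.var} and Chebyshev's inequality, $\PR(J\one_{K^n_s}(\phi)<\kappa)\le\beta$. Hence $\PR(\phi\in K^{n+1}_s)\ge M-\beta\ge2\kappa$. By induction, $\PR(\phi\in K_s)\ge2\kappa$. Now apply the same Chebyshev bound to $K_s$. \qed

\medskip

Write $\en_s(v,v')=-\langle v,Q_sv'\rangle$ and $\en_s(v)=\en_s(v,v)$. Thus $\en_s(v)$ is $h\|v\|_2^2$ plus $t$ times the sum of $(v(x)-v(y))^2$ over the edges $xy$ inside $R_s\cup\Lambda^c$.

\begin{lemma}\label{l.hardy}
For every function $v$ supported on $R_s$,
\[
\sum_{x\text{ good at height }s}v(x)^2\le\frac8{\kappa^2\tau}\,\en_s(v).
\]
\end{lemma}

\noindent{\bf Proof.}
Lit points do not belong to $\Gamma$, so $K:=K_s$ is contained in $R_s\cup\Lambda^c$. Keeping only the edges inside $K$,
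\[
\en_s(v)\ge\tau\Big(\sum_{x\in K}J\one_K(x)v(x)^2-\langle v\one_K,J(v\one_K)\rangle\Big)\ge\tau(\kappa-\rho)\sum_{x\in K}v(x)^2.
\]
By \eqref{e.rho}, $\tau\sum_Kv^2\le2\kappa^{-1}\en_s(v)$.

A good vertex $x\in R_s\setminus K$ has at least $\kappa d$ neighbours $y\in K$. For each of them, $v(x)^2\le2(v(x)-v(y))^2+2v(y)^2$. Multiply by $t$ and sum over all such pairs to get
\[
\kappa\tau\sum_{x\text{ good},\ x\notin K}v(x)^2\le2\en_s(v)+2\tau\sum_Kv^2\le(2+4/\kappa)\en_s(v).
\]
The two bounds together give the lemma. \qed

\subsection{Escape of the walk}

For $s\in[0,1]$, let $\mu_s$ be the sub-probability law of $Y_s$ given $\Gamma$. Write $\mu_s(\mathrm{bad})$ for the mass that it gives to the vertices that are bad at height $s$.

\begin{lemma}\label{l.bad}
If $M\ge3\kappa$, $s\le1$ and $\tau s\le\tau_0$, then $\E\,\mu_s(\mathrm{bad})\le1/4$.
\end{lemma}

\noindent{\bf Proof.}
Let $Z_s(x,y)$ be the total weight of the sequences of steps along edges that lead from $x$ to $y$ at increasing heights in $(0,s]$. A step may be made at an arbitrary height $s'$, with weight $t\dd s'$, or across a bar of $\omega$, with weight one. The empty sequence has weight one. Each jump of $Y$ is of one of these two kinds, so $\mu_s(y)\le Z_s(\phi,y)$.

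The kernel $Z_s$ is equivariant and does not depend on $\Lambda$. Put $Z_s(y)=\sum_xZ_s(x,y)$. By mass transport, the Cauchy--Schwarz inequality and Lemma~\ref{l.core},
\[
\E\,\mu_s(\mathrm{bad})\le\E\big[Z_s(\phi);\phi\text{ is bad at height }s\big]\le\beta^{1/2}\big(\E Z_s(\phi)^2\big)^{1/2}.
\]
To bound the second moment, first allow steps only along a finite set of edges, so that all moments are finite. For each allowed edge $yy'$, the quantity $Z_s(y)$ grows continuously at rate $tZ_s(y')$, and it also jumps by $Z_s(y')$ at rate $t$. Hence
\[
\partial_s\E Z_s(y)^2\le t\sum_{y'\sim y}\E\big[4Z_s(y)Z_s(y')+Z_s(y')^2\big]\le5\tau\max_z\E Z_s(z)^2.
\]
Gronwall's inequality and monotone convergence give $\E Z_s(\phi)^2\le e^{5\tau s}$. The claim now follows from \eqref{e.rho}. \qed

\begin{lemma}\label{l.boot}
If $\tau\ge\tau_0$ and $M\ge1/10$, then $M\ge1/8$.
\end{lemma}

\noindent{\bf Proof.}
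Note that $1/10=3\kappa$. Given $\Gamma$, define, for $s\in[0,1]$,
\[
v_s(x)=\sum_{n\ge0}\mathbf P\big(Y_{n+s}=x,\ Y_j\ne\phi\text{ for }1\le j\le n\big),
\]
where $\mathbf P$ is the law of $Y$. Then $v_0(\phi)=1$, $v_1(\phi)=r$, and $v_1(x)=v_0(x)$ for $x\ne\phi$.

Since $Q_s$ is symmetric, both $v_s$ and $\mu_s$ solve $\partial_sv=Q_sv$ between relabellings. At a relabelling they are transported by a bijection, which preserves inner products. This evolution multiplies the maximum norm by at most $e^{-hs}$. The maximum of $v_0$ therefore cannot be attained at $x\ne\phi$, and so $0\le v_s\le1$. Differentiating the squared norms gives
\begin{equation}\label{e.energy}
2\int_0^1\en_s(v_s)\dd s=\|v_0\|_2^2-\|v_1\|_2^2=1-r^2,\qquad2\int_0^1\en_s(\mu_s)\dd s\le1.
\end{equation}

We have $\langle\mu_0,v_0\rangle=1$ and $\partial_s\langle\mu_s,v_s\rangle=-2\en_s(\mu_s,v_s)$. By the Cauchy--Schwarz inequality and \eqref{e.energy}, for every $s\in[0,1]$,
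\[
\sqrt{1-r^2}\ge1-\langle\mu_s,v_s\rangle\ge1-\|v_s\one_{\mathrm{good}}\|_2-\mu_s(\mathrm{bad}).
\]
The second inequality uses $\|\mu_s\|_2\le1$ and $v_s\le1$.

Average this over $s\in[0,w]$, where $w=\tau_0/\tau\le1$. By Lemma~\ref{l.hardy} and \eqref{e.energy},
\[
\frac1w\int_0^w\|v_s\one_{\mathrm{good}}\|_2\dd s\le\Big(\frac4{\kappa^2\tau w}\Big)^{1/2}=\frac14.
\]
Taking expectations and using Lemma~\ref{l.bad}, we find that $\E\sqrt{1-r^2}\ge1/2$. Hence
\[
\E(1-r)\ge\tfrac12\,\E(1-r^2)\ge\tfrac18.
\]
By Lemma~\ref{l.escape}, the loop of $(\phi,0)$ fails to be confined with probability at least $1/8$. As $\Lambda\uparrow V$ this probability decreases to $M$, because dark loops are finite. \qed

\medskip
\noindent{\bf Proof of Proposition~\ref{p.large}.}
Fix $\tau\ge\tau_0$. The function $h\mapsto M(\tau,h)$ is continuous on $(0,\infty)$ and tends to one as $h\to\infty$. By Lemma~\ref{l.boot}, it takes no value in $[1/10,1/8)$. It is therefore at least $1/8$ for every $h>0$. Letting $h\downarrow0$ gives $p_\infty(\tau)\ge1/8$. \qed

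\end{document}
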